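\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{stir}{Stirring Lemma}
\newtheorem*{transport}{Transport Lemma}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\E{\mathbb{E}}\def\Pr{\mathbb{P}}\def\eps{\epsilon}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cQ{\mathcal{Q}}
\def\cN{\mathcal{N}}\def\cM{\mathcal{M}}\def\cP{\mathcal{P}}\def\cE{\mathcal{E}}
\def\Diff{\operatorname{Diff}}\def\dist{\operatorname{dist}}
\def\sep{\operatorname{sep}}\def\Int{\operatorname{Int}}
\def\HS{\mathrm{HS}}

\title{Ergodic theory of generic limits of conservative systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We ask what becomes of the Oxtoby--Ulam theorem when the invariant volume is not prescribed. Consider the $C^1$ closure of the set of diffeomorphisms of a closed manifold that preserve some smooth volume. We prove that a generic element of this space without dominated splitting has no physical measure, and that the empirical measures of Lebesgue almost every orbit accumulate on \emph{every} invariant measure. Domination is exactly the obstruction.

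In the $C^0$ topology the corresponding closure turns out to be the set of all chain recurrent homeomorphisms. We prove the conjecture of Abdenur and Andersson that generic chain recurrent maps and homeomorphisms are wicked. We also prove the $C^0$ Palis conjecture for homeomorphisms in every dimension.
\end{abstract}

\section{Introduction}

Oxtoby and Ulam \cite{OU} proved that a generic homeomorphism preserving a given volume is ergodic, so that almost all orbits have the same statistics. Abdenur and Andersson \cite{AA} showed that when conservation is dropped, Birkhoff averages still converge Lebesgue almost everywhere, although in dimension at least two there are no physical measures. They traced this to the abundance of trapping regions. They conjectured that a generic system \emph{without} trapping regions is as bad as possible: the averaged iterates of Lebesgue measure should accumulate on every invariant measure. They called such systems \emph{wicked}.

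Between the conservative and the dissipative settings lies a third one, formed by the systems that preserve some volume, not fixed in advance, together with their limits. We show that in the $C^0$ topology these are exactly the homeomorphisms without trapping regions, and we prove the conjecture. Our main result is that the phenomenon survives in differentiable dynamics.

\begin{theorem*}
Let $M$ be a closed connected manifold of dimension at least two, and let $f$ be generic in the $C^1$ closure of the diffeomorphisms of $M$ preserving a smooth volume. Then either $f$ has a dominated splitting, or for Lebesgue almost every $x$ the measures
\[ \frac1n\sum_{k=0}^{n-1}\delta_{f^k(x)} \]
diverge and accumulate on all invariant probabilities of $f$.
\end{theorem*}

The source of this divergence is ergodicity. Without domination, a small perturbation produces tiny periodic islands that imitate any chosen invariant measure. The perturbed map preserves many volumes, and some of them put almost all their mass on the islands. A second perturbation makes such a volume ergodic. Lebesgue almost every orbit, wherever it starts, must then spend almost all its time on the islands.

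\section{Some background}

Ruelle \cite{Ru} and Takens \cite{Tk} asked whether Birkhoff averages can diverge on a set of positive volume in persistent classes of smooth systems. Hofbauer and Keller \cite{HK} found quadratic maps with this behaviour. Kiriki and Soma \cite{KS} found it densely in Newhouse domains of surface diffeomorphisms, on wandering domains. The results closest in form to ours are those of Abdenur and Andersson on maps conjugate to expanding circle maps \cite{AA}, and of Talebi \cite{Ta} on a closed set of rational maps. Both pass from statistical instability to generic divergence by a Baire argument, which we use in Section \ref{s.crit}.

For a fixed volume, Avila, Crovisier and Wilkinson \cite{ACW} proved that $C^1$-generic diffeomorphisms with positive entropy are ergodic. We need to produce ergodicity in the opposite regime, where there is no domination. We know of no published result that does this, so we include a complete proof of the perturbation lemma that we use (the Stirring Lemma of Section \ref{s.C1}).

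That proof borrows three ideas. Controlling periodic loops by perturbing at one isolated point of the trajectory goes back to Kaloshin and Hunt \cite{KH}. The two-point motion is a standard tool for random flows, see \cite{DKK}. Playing the size of a boundary against the number of pivotal sites comes from the uniqueness theorems of percolation \cite{AKN,BK}.

The $C^0$ proofs rest on the homeomorphic measures theorem of \cite{OU}, applied cell by cell as in \cite{AP}. For the topological dynamics of generic homeomorphisms see \cite{AHK}.

\section{The Results}

Throughout, $M$ is a closed connected smooth manifold of dimension $d$. A \emph{volume} is a probability measure with a smooth positive density. We fix one, $m$, and call it Lebesgue measure. The space $\cM$ of probabilities on $M$ carries the Kantorovich distance $\dist$, and $\cM_f$ is the set of $f$-invariant probabilities. We write
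\[ e^f_n(x)=\frac1n\sum_{k=0}^{n-1}\delta_{f^k(x)},\qquad m_n=\frac1n\sum_{k=0}^{n-1}f^k_*m=\int e_n^f(x)\,dm(x). \]
A measure $\nu$ is \emph{physical} if $e_n^f(x)\to\nu$ on a set of positive Lebesgue measure.

\begin{definition}
Let $f$ be continuous and not uniquely ergodic. We say that $f$ is
\begin{itemize}
\item \emph{wicked} \cite{AA} if $m_n$ accumulates on every element of $\cM_f$;
\item \emph{utterly wicked} if for every $\nu\in\cM_f$ there are $n_k\to\infty$ such that $e^f_{n_k}(x)\to\nu$ for $m$-almost every $x$.
\end{itemize}
\end{definition}

For a volume $\mu$, let $\Diff^1_\mu(M)$ be the set of $C^1$ diffeomorphisms preserving $\mu$, and put
\[ \cQ(M)=\overline{\bigcup_{\mu}\Diff^1_\mu(M)}\subset\Diff^1(M). \]
This is a Baire space. A \emph{dominated splitting} is a nontrivial continuous invariant splitting $TM=E\oplus F$ such that, for some $N$, we have $\|Df^N|_E\|\,\|(Df^N|_F)^{-1}\|\le1/2$ at every point. To specify $N$ we say \emph{$N$-dominated}.

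\begin{theorem}\label{thA}
Let $d\ge2$. There is a residual subset of $\cQ(M)$ whose elements $f$ satisfy the following.
\begin{enumerate}[i)]
\item If $f$ has no dominated splitting, it is utterly wicked.
\item If $f$ has a dominated splitting, it is not wicked.
\end{enumerate}
\end{theorem}

\begin{remark}
On every $M$, case i) covers a nonempty open subset of $\cQ(M)$. Indeed, for each $1\le i<d$, a fixed point whose $i$-th and $(i+1)$-th eigenvalues, ordered by modulus, are non-real conjugates robustly forbids a splitting with $\dim E=i$.

If $TM$ has no proper subbundle, case i) is the only one. This applies to even-dimensional spheres and to surfaces with nonzero Euler characteristic. There, a generic element of $\cQ(M)$ has divergent Birkhoff averages almost everywhere.
\end{remark}

Recall that $f$ is \emph{chain recurrent} if for every $\eps>0$ every point lies on a periodic $\eps$-chain. As $M$ is connected, any two points are then joined by $\eps$-chains. The chain recurrent systems form a closed set in the $C^0$ topology. The next theorem proves the conjecture of \cite{AA} in a stronger form, and explains why Theorem \ref{thA} is its differentiable counterpart.

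\begin{theorem}\label{thB}
Let $\cC$ be either the space of chain recurrent continuous maps of $M$, with $d\ge1$, or the space of chain recurrent homeomorphisms of $M$, with $d\ge2$. Then a generic element of $\cC$ is utterly wicked. In the second case, $\cC$ is the $C^0$ closure of the set of homeomorphisms that preserve a volume.
\end{theorem}

Bonatti and Pujals asked (see \cite{AA}) whether the conjecture of Palis \cite{Pa} on finitude of attractors holds in the $C^0$ topology. It is observed in \cite{AA} that for homeomorphisms in dimension at most three this follows by smoothing. Smoothing is not available in general, and our proof does without it.

\begin{theorem}\label{thC}
Let $d\ge2$. There is a $C^0$-dense set of homeomorphisms of $M$ having finitely many attracting periodic orbits whose basins together have full Lebesgue measure.
\end{theorem}

We end this section with two remarks.
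\begin{itemize}
\item Theorem \ref{thA} comes from a complete failure of statistical stability. Let $f$ be generic in $\Diff^1_\mu(M)$ and without dominated splitting, and let $\nu\in\cM_f$. We show that an arbitrarily $C^1$-small perturbation of $f$ has a physical measure that is a volume, has a basin of full measure, and is as close to $\nu$ as we wish.
\item The space $\cQ(M)$ is nowhere dense in $\Diff^1(M)$. We do not decide whether Birkhoff averages converge almost everywhere for generic elements of $\Diff^1(M)$. Nor do we treat all chain recurrent $C^1$ diffeomorphisms.
\end{itemize}

\section{Wicked and utterly wicked}\label{s.crit}

\subsection{Implications}

An utterly wicked map is wicked, by dominated convergence. Applying the definition to a countable dense subset of $\cM_f$, we also see that for almost every $x$ the accumulation set of $e_n^f(x)$ is all of $\cM_f$. So Birkhoff averages diverge almost everywhere, and there is no physical measure.

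\subsection{A criterion}

Say that $g$ \emph{$\delta$-imitates} $\nu$ if for some $n>1/\delta$ we have
\[ m\{x:\dist(e^g_n(x),\nu)<\delta\}>1-\delta. \]
This is a $C^0$-open condition on $g$. It holds if $g$ is ergodic for a volume $\lambda$ with $\dist(\lambda,\nu)<\delta$.

\begin{lemma}\label{crit}
Let $\cC$ be a Baire space of continuous maps of $M$, with a topology at least as fine as the $C^0$ topology. Suppose that
\begin{enumerate}[(a)]
\item an open and dense subset of $\cC$ contains no uniquely ergodic map;
\item for every $f$ in a dense set $\cD\subset\cC$, every $\nu\in\cM_f$ and every $\delta>0$, the map $f$ is a limit of elements of $\cC$ that $\delta$-imitate $\nu$.
\end{enumerate}
Then a generic element of $\cC$ is utterly wicked.
\end{lemma}

\begin{proof}
Let $(\nu_i)$ be dense in $\cM$. For $q\ge1$, let $\mathcal U_{i,q}$ be the set of $f\in\cC$ such that either $\dist(\cM_f,\nu_i)>1/q$, or $f$ $(2/q)$-imitates $\nu_i$. This set is open, since $\cM_f$ is upper semicontinuous in $f$. It is dense by (b), applied with $\delta=1/q$.

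Let $f$ belong to every $\mathcal U_{i,q}$ and let $\nu\in\cM_f$. Choosing $\nu_i$ within $1/q$ of $\nu$, we find that $f$ $(3/q)$-imitates $\nu$ for every $q$. Hence a subsequence of $e_n^f$ converges to $\nu$ in measure, and a further subsequence converges almost everywhere.
\end{proof}

\section{Proof of Theorem \ref{thA}}\label{s.C1}

The theorem follows from known perturbation results and the following lemma.

\begin{stir}
Let $d\ge2$ and let $\mu$ be a volume. The diffeomorphisms that are ergodic for $\mu$ are dense in $\Diff^1_\mu(M)$.
\end{stir}

We first deduce the theorem, and then prove the lemma. These are the published results we need.

\begin{enumerate}[(F1)]
\item For generic $f\in\Diff^1_\mu(M)$:
\begin{itemize}
\item every periodic orbit is hyperbolic or, if $d=2$, has non-real eigenvalues \cite{Ro};
\item every ergodic measure is a limit of periodic measures (the ergodic closing lemma \cite{Ma}, in its conservative form \cite{Ar});
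\item hyperbolic periodic orbits exist, and the homoclinic class of each is $M$ \cite{BC}.
\end{itemize}
\item $C^\infty$ diffeomorphisms are dense in $\Diff^1_\mu(M)$ \cite{Av}.
\item Given $K$ and $\eps$, there are $N$ and $n_0$ with the following property \cite{BGV}. Take a periodic sequence of $d\times d$ matrices, of period at least $n_0$, bounded by $K$ together with their inverses. Either it has an $N$-dominated splitting, or it has an $\eps$-perturbation whose product over the period has all its eigenvalues of the same modulus.
\item If $f\in\Diff^1(M)$ has a dominated splitting $E\oplus F$, there is a compact set $\mathcal O_f\subset\cM_f$ such that $\dist(e_n^f(x),\mathcal O_f)\to0$ for almost every $x$ \cite{CE}, and $h_\nu(f)\ge\int\log|\det Df|_F|\,d\nu$ for every $\nu\in\mathcal O_f$ \cite{CCE}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $\cD$ be the union, over all volumes $\mu$, of the residual sets given by (F1). It is dense in $\cQ=\cQ(M)$. Its elements have infinitely many hyperbolic periodic orbits, so an open and dense subset of $\cQ$ consists of maps with at least two.

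\medskip\emph{The dominated case.}
Let $f\in\cQ$ have a dominated splitting and a hyperbolic periodic orbit, carrying the measure $\nu$. The orbit persists for nearby conservative maps, so its Lyapunov exponents add up to zero. By domination, $\int\log|\det Df|_F|\,d\nu>0=h_\nu(f)$. Hence $\nu\notin\mathcal O_f$.

Since $\nu$ is an extreme point of $\cM_f$, Milman's theorem shows that it is not in the closed convex hull of $\mathcal O_f$. By (F4), that hull contains every accumulation point of $m_n$. This proves ii).

\medskip\emph{The undominated case.}
The maps with a dominated splitting form an open subset of $\cQ$. Let $\cN$ be the interior of its complement. It suffices to check hypothesis (b) of Lemma \ref{crit} for $\cN$. So let $f\in\cD\cap\cN$ preserve $\mu$, and fix $\nu\in\cM_f$ and $\delta,\eps>0$. By (F1), $\nu$ is within $\delta/2$ of a convex combination $\sum a_i\nu_{O_i}$ of periodic measures.

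\smallskip\emph{Step 1: changing the orbits.}
Suppose $O_i$ is hyperbolic. Its homoclinic class is $M$, so finitely many transverse homoclinic orbits form with $O_i$ a hyperbolic set that is as dense as we like. By shadowing, there are hyperbolic periodic orbits that follow each of these homoclinic orbits once and spend the rest of an arbitrarily long period near $O_i$. We obtain periodic orbits converging to $M$ in the Hausdorff topology, with measures converging to $\nu_{O_i}$.

Only finitely many of them have an $N$-dominated splitting, since otherwise we would get one on $M$ in the limit. So we may replace $O_i$ by an orbit to which the second alternative of (F3) applies.

Read the derivatives in volume-preserving charts, and multiply the perturbed matrices by scalars so that their determinants are $\pm1$. All eigenvalues of their product now have modulus one. Such a matrix is a limit of matrices that preserve a positive definite quadratic form. To see this, write it as a direct sum of companion matrices and perturb each polynomial to a real one with simple roots on the unit circle.

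Thus along each $O_i$ there are matrices of determinant $\pm1$, which are $C\eps$-close to the derivatives of $f$ and whose product preserves a positive definite form. Here $C$ depends only on $f$ and $\mu$. For a non-hyperbolic $O_i$ the derivatives themselves will do.

\smallskip\emph{Step 2: making islands.}
By (F2), take a smooth $f_1\in\Diff^1_\mu(M)$ very close to $f$. The $O_i$ have continuations, which we still call $O_i$. There is $f_2\in\Diff^1_\mu(M)$, $C\eps$-close to $f_1$, which near each point of each $O_i$ \emph{is} the linear map of Step 1.

This is the conservative Franks lemma (compare \cite{BDP}), and we recall the argument. We must extend a smooth volume-preserving germ $\vartheta$ at $0$, with $\|D\vartheta(0)-I\|\le C\eps$. Join it to its linear part through the germs $\vartheta(sx)/s$, and then to the identity along a one-parameter subgroup. The generating vector fields are divergence free, vanish at $0$, and have derivative at most $C\eps$ on a small ball $B(0,\rho)$. By the Poincar\'e lemma they derive from $(d-2)$-forms of size $C\eps\rho^2$, with derivative of size $C\eps\rho$. Cutting these forms off at scale $\rho$ gives the extension.

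\smallskip\emph{Step 3: changing the volume.}
Near a point of $O_i$, the return map of $f_2$ preserves a positive definite form. Take a bump function of this form and carry it along the orbit. We obtain a smooth $f_2$-invariant function $w_i\ge0$, with $\int w_i\,d\mu=1$, supported as near $O_i$ as we like. For $0<\theta<1$,
\[ \lambda=\Big(\theta+(1-\theta)\sum a_iw_i\Big)\mu \]
is an $f_2$-invariant volume. We may arrange that $\dist(\lambda,\nu)<\delta$.

Apply the Stirring Lemma \emph{to the volume $\lambda$}. It gives $G\in\Diff^1_\lambda(M)\subset\cQ$, arbitrarily close to $f_2$ and ergodic for $\lambda$. Then $G$ $\delta$-imitates $\nu$. It is $C\eps$-close to $f$, and it lies in $\cN$ if $\eps$ is small.
\end{proof}

We turn to the Stirring Lemma. For the rest of this section the preserved volume is called $m$, and $dx$ stands for $dm(x)$. Fix $f\in\Diff^1_m(M)$, $\eps\in(0,1/2)$, and a continuous $\varphi$ with $|\varphi|\le1$ and $\int\varphi\,dm=0$. We shall find $G\in\Diff^1_m(M)$, arbitrarily close to $f$, and $\tau\ge1$ such that
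\begin{equation}\label{goal}
\Big\|\frac1\tau\sum_{k<\tau}\varphi\circ G^k\Big\|_{L^2}^2<15\eps .
\end{equation}
This is an open condition on $G$. The left-hand side bounds the squared norm of the projection of $\varphi$ on the $G$-invariant functions. So the lemma follows from Baire's theorem, applied to countably many $\varphi$ and $\eps$.

The map $G$ will be random, with independent pieces at many scales. We first suppose that the finest layer is drawn afresh at each iterate, which gives a Markov chain. We show that this chain equidistributes long before it returns to a place it has already visited, at the scale of that layer. The layer can then be frozen.

Below, $J$ is a large integer. The letters $C$ and $c$ denote positive constants that depend only on $M$, $m$ and $f$.

\subsection*{Kicks}

Take a Riemannian metric whose volume is $m$. By Moser's theorem, each $p\in M$ is the origin of a volume-preserving chart. We may take these charts to have uniformly bounded derivatives, and to distort distances by a factor at most $1.1$ on a ball of fixed radius. With $r_0$ a small constant, put
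\[ t=J^{-2},\qquad r_j=2^{-j}r_0\quad(0\le j\le J),\qquad \ell=r_J. \]
As $d\ge2$, there are smooth divergence-free fields $\xi_v$ on $\mathbb R^d$, linear in $v\in\mathbb R^d$, equal to $v$ on $B(0,7)$ and supported in $B(0,9)$.

A \emph{kick} at $(p,r)$ is the time-one map of $r\xi_v(x/r)$ in the chart at $p$, where $v$ is uniformly distributed in $B(0,t)$. It preserves $m$ and is supported in $B(p,10r)$. It moves points by at most $Ctr$ and is $Ct$-close to the identity in the $C^1$ topology. On $B(p,5r)$ it is, in the chart, the translation by $rv$.

Let $\cP_j$ be a maximal $r_j$-separated subset of $M$. The \emph{layer} $h_j$ is the composition, in a fixed order, of kicks at $(p,r_j)$ for $p\in\cP_j$. Let $\eta$ be one more layer, with the same law as $h_J$. All kicks are independent. Put
\[ H_j=h_j\circ\dots\circ h_J,\qquad g=f\circ H_0,\qquad G=\eta\circ g. \]

Only boundedly many kicks of each layer act on a given point. Hence the kicks of $H_j$ move a point by at most $Ctr_j\le r_j/10$ in total, and any partial composition of kicks is $CJt$-close to the identity in the $C^1$ topology. In particular $G\to f$ uniformly as $J\to\infty$. Let $\Lambda\ge1$ be a bi-Lipschitz constant for all partial compositions of the factors of $G$.

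We use three properties of the kick at $(p,r)$, where $r=r_j$ and $p\in\cP_j$. The layer $\eta$ has the same properties.

\begin{enumerate}[(K1)]
\item If $d(x,p)\ge11r$, this kick does not act on $x$ in the composition, whatever the other kicks are.
\item If $d(x,p)<r$ then, given all other kicks, $g(x)$ has a density bounded by $C(tr)^{-d}$.
\item Let $H'$ and $H''$ be obtained from $H_j$ by two independent resamplings of this kick. Given all other kicks, every measurable $u\ge0$ satisfies
\[ \E\int_{B(p,3r)}u(H'x,H''x)\,dx\ \ge\ c(tr)^{-d}\int_{B(p,r)}\int_{B(y,ctr)}u(y,z)\,dz\,dy. \]
\end{enumerate}

The first two properties are immediate. For (K3), let $x$ be distributed by Lebesgue measure, and let $v'$ and $v''$ be uniform in $B(0,t)$. Then $(x+rv',x+rv'')$ has density at least $c(tr)^{-d}$ at pairs less than $tr$ apart. The other kicks of $H_j$ preserve $m$, are $2$-bi-Lipschitz, and move points by at most $r/10$.

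A \emph{kernel} is a measurable $A\ge0$ on $M\times M$ with $\int A(x,y)\,dy\le1$ for all $x$ and $\int A(x,y)\,dx\le1$ for all $y$. The density $K(x,\cdot)$ of $\eta(x)$ has a version that is a kernel, is bounded by $C(t\ell)^{-d}$, and vanishes when $d(x,y)>\ell$.

Given $g$, let $(X_k)_{k\in\mathbb Z}$ be the stationary Markov chain with $X_0\sim m$ and
\[ X_{k+1}=\eta_k(g(X_k)), \]
where the $\eta_k$ are independent copies of $\eta$. Its transition operator $P\psi(x)=\int K(gx,y)\psi(y)\,dy$ is a contraction of $L^2(m)$. We write $\Pr_g,\E_g$ when $g$ is fixed, and $\Pr,\E$ when we also average over $g$.

\subsection*{Loops}

The next lemma says that a path with an isolated point is unlikely to end at a prescribed place.

\begin{lemma}\label{isolated}
Let $12\ell\le a\le\operatorname{diam}M$, let $y,z\in M$, and let $A_0,\dots,A_b$ be non-random kernels, with $b\ge0$. Let $Y\ge0$ be a function of the values of $g$ at finitely many given points outside $B(y,a)$. Then
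\[ \E\Big[Y\int A_0(gy,y_1)A_1(gy_1,y_2)\cdots A_b(gy_b,z)\,dy_1\cdots dy_b\Big]\le C(ta)^{-d}\,\E Y, \]
where the $y_i$ range over $M\setminus B(y,a)$.
\end{lemma}

\begin{proof}
Let $j$ be the least index with $12r_j\le a$, so that $r_j\ge ca$. Take $p\in\cP_j$ with $d(p,y)<r_j$, and condition on all kicks except the one at $(p,r_j)$. Let $g'$ be $g$ with that kick removed. By (K1), $g=g'$ outside $B(y,a)$. So $Y$ is now constant, and the integral is at most $u(gy)$, where
\[ u(w)=\int_{M^b} A_0(w,y_1)A_1(g'y_1,y_2)\cdots A_b(g'y_b,z)\,dy_1\cdots dy_b. \]
Integrate in $w,y_1,\dots,y_b$, in this order. Since $g'$ preserves $m$, we get $\int u\,dm\le1$. Now apply (K2).
\end{proof}

Let $\sep(x_1,\dots,x_k)=\min_{i\ne j}d(x_i,x_j)$. We write $L(k)$ for any quantity bounded by $\exp(C\log^2(Jk))$.

\begin{lemma}\label{loops}
For $\rho\ge12\ell$ and $k\ge1$, we have $\Pr\big(\sep(X_0,\dots,X_k)<\rho\big)\le L(k)\rho^d$.
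\end{lemma}

\begin{proof}
Let $Z_k$ be the supremum, over $q\le k$ and non-random kernels $A_1,\dots,A_q$, of
\[ \E\int_{\sep(x_1,\dots,x_q)\ge12\ell}\ \prod_{i\in\mathbb Z/q\mathbb Z}A_i(gx_i,x_{i+1})\,dx_1\cdots dx_q. \]
Lemma \ref{isolated} with $a=12r_0$ gives $Z_1\le Ct^{-d}$.

For $q\ge2$, split the domain into at most $CJ$ classes $a\le\sep<2a$, and then according to a closest pair. This pair cuts the loop into two arcs. After a cyclic relabelling it is $(x_1,x_{b+1})$, with $1\le b\le q/2$.

Fix $x_1,\dots,x_{b+1}$ and apply Lemma \ref{isolated} to the long arc, with $y=x_{b+1}$, $z=x_1$ and $Y=\prod_{i\le b}A_i(gx_i,x_{i+1})$. This removes the long arc at the cost of a factor $C(ta)^{-d}$. Next integrate $x_{b+1}$ over $B(x_1,2a)$. The function
\[ (w,x_1)\mapsto\int_{B(x_1,2a)}A_b(w,x)\,dx \]
is $Ca^d$ times a kernel, so what remains is a loop of length $b$. Therefore
\[ Z_k\le CJk^2t^{-d}\,(1+Z_{\lfloor k/2\rfloor}), \]
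and $Z_k\le L(k)$ follows by induction.

If $\sep(X_0,\dots,X_k)<\rho$, choose $i<j$ with $d(X_i,X_j)<\rho$ and $j-i$ minimal. Then $X_i,\dots,X_{j-1}$ are $\rho$-separated. Integrating $X_j$ over $B(X_i,\rho)$ as above, we see that each choice of $(i,j)$ has probability at most $C\rho^dZ_k$.
\end{proof}

\subsection*{Twins}

Put $n=J^8$. The noise acts only at scale $\ell$, so one would expect a Hilbert--Schmidt norm $\|P^n\|_{\HS}$ of the order of a power of $1/\ell$. The frozen layers make it far smaller.

\begin{lemma}\label{twins}
We have $\E\|P^n\|_{\HS}^2\le L(n)$.
\end{lemma}

\begin{proof}
For a path $x=(x_0,\dots,x_n)$, let
\[ W(x)=\prod_{k<n}K(gx_k,x_{k+1}),\qquad s(x)=\sep(x_0,\dots,x_{n-1}). \]
Then $\|P^n\|^2_{\HS}$ is the integral of $W(x)W(x')$ over all pairs of paths with $x_0'=x_0$ and $x'_n=x_n$. At the cost of a factor $2$ we assume $s(x)\le s(x')$.

Let $s_1=96\Lambda\ell$. The integral of $W(x')$ over its interior points is at most $C(t\ell)^{-d}$. So by Lemma \ref{loops}, the pairs with $s(x)<s_1$ contribute at most $L(n)$.

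Split the other pairs into at most $CJ$ classes $s\le s(x)<2s$, where $s=2^is_1$. The last class is $s(x)\ge s$, with $s$ comparable to a small constant $s_*\le r_0$. For each class, including the last,
\begin{equation}\label{class}
\E\int_{\text{class}}W(x)\,dx\le L(n)s^d.
\end{equation}
Fix a class, and put $a=s/(8\Lambda)\ge12\ell$ and $\Delta=\{(y,y'):d(y,y')<a\}$.

\smallskip\emph{Twins that part.}
Suppose there is a first $k\le n-1$ with $(x_k,x'_k)\notin\Delta$. Where $W(x)W(x')\neq0$, we have
\[ a\le d(x_k,x'_k)\le\Lambda a+2\ell<s/2. \]
Both paths are $s$-separated. So $x'_k$ is at distance at least $a$ from $x_0,\dots,x_{n-1}$ and from every other $x'_i$ with $i\le n-1$.

Apply Lemma \ref{isolated} with $y=x'_k$, $z=x_n$ and $Y=W(x)\prod_{i<k}K(gx'_i,x'_{i+1})$. Then integrate out $x'_k,\dots,x'_1$ and use \eqref{class}. The contribution is at most $nC(ta)^{-d}L(n)s^d\le L(n)$.

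\smallskip\emph{Twins that stay together.}
Suppose $(x_k,x_k')\in\Delta$ for all $k\le n-1$. Bound $K(gx'_{n-1},x_n)$ by $C(t\ell)^{-d}$ and integrate out $x_n$.

Let $j_0$ be the least index with $12r_{j_0}\le a$, so that $r_{j_0}>a/24$. Condition on the layers $h_j$ with $j<j_0$. The remaining kicks that can act on $x_k$ or $x'_k$ have centres within $2a$ of $x_k$. Since $s\ge8a$, the factors $K(gx_k,x_{k+1})K(gx'_k,x'_{k+1})$ with different $k$ are independent. Their expectations give the transition density of the operator
\[ QF(x,x')=\E\,F(\eta gx,\eta'gx'), \]
where $\eta'$ is an independent copy of $\eta$ and the expectation is over $H_{j_0}$, $\eta$ and $\eta'$.

After integrating in $x_0$, the pair $(x_1,x_1')$ has density at most $C(t\ell)^{-d}$. So the contribution is at most $C(t\ell)^{-2d}\|Q1_\Delta\|^{n-2}$, with the operator norm of $L^2(M\times M)$. We claim that
\begin{equation}\label{gap}
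\|Q1_\Delta\|^2\le1-cJ^{-6}.
\end{equation}
Granting this, the contribution is at most $\exp(CJ-cJ^2)$, and the lemma follows.

\smallskip\emph{Proof of \eqref{gap}.}
Let $F$ vanish outside $\Delta$. Since $\eta g\times\eta'g$ preserves $m\times m$,
\[ \cE:=\|F\|^2-\|QF\|^2=\iint\operatorname{Var}F(\eta gx,\eta'gx')\,dx\,dx'. \]
We first show that there are constants $c_1,C_1$ such that, for $j_0\le j\le J$,
\begin{equation}\label{dirichlet}
(tr_j)^{-d}\iiint_{\substack{d(y,z)<c_1tr_j\\ d(y,y')>C_1r_j}}|F(y,y')-F(z,y')|^2\,dy\,dz\,dy'\le C\cE,
\end{equation}
and that for $j=J$ the restriction on $d(y,y')$ can be dropped.

Put $r=r_j$ and $g=b\circ H_j$. For each $p\in\cP_j$, the variance is at least the expected conditional variance given all kicks except the one at $(p,r)$. That conditional variance is half the mean square difference between two resamplings.

Use this bound for $x\in B(p,3r)$ and $x'\notin B(p,11r)$, so that the resampling does not affect $x'$. Apply (K3), substitute $y'=H_jx'$, and sum over $p$. The balls $B(p,3r)$ have bounded overlap and the balls $B(p,r)$ cover $M$, so
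\[ (tr)^{-d}\,\E\iiint_{\substack{d(y,z)<ctr\\ d(y,y')>13r}}|F(\eta by,\eta'by')-F(\eta bz,\eta'by')|^2\le C\cE. \]
The maps $\eta b$ and $\eta'b$ preserve $m$, are $\Lambda$-bi-Lipschitz, and are within $\ell\le r$ of $b$. Changing variables gives \eqref{dirichlet}. For $j=J$, resample a kick of $\eta$ instead. This never affects the second coordinate, so no restriction is needed.

Now fix $y'$ and work in the chart centred at $y'$, where $F(\cdot,y')$ is supported in $B(0,2a)$. Let $e$ be a coordinate unit vector. Translate the half-ball $\{|y|<2a,\ y\cdot e\ge0\}$ successively by
\[ C_2r_Je,\quad C_2r_{J-1}e,\quad\dots,\quad C_2r_{j_0}e, \]
where $C_2$ is a large constant. During the translation of index $j<J$ it stays in $\{y\cdot e\ge C_2r_j/2\}$, where \eqref{dirichlet} applies. At the end it has left the support of $F(\cdot,y')$. It never leaves the chart, provided $s_*$ is small.

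Cut the translation of index $j$ into at most $C/t$ steps $w$, with $|w|<c_1tr_j/4$. Compare both $F(y,y')$ and $F(y+w,y')$ with $F(z,y')$, and average over $z\in B(y,c_1tr_j/4)$. By \eqref{dirichlet}, each step changes $F$ by at most $C\cE^{1/2}$ in $L^2(dy\,dy')$. Add up the steps, and do the same for $-e$. We get $\|F\|\le CJt^{-1}\cE^{1/2}=CJ^3\cE^{1/2}$, which is \eqref{gap}.
\end{proof}

\subsection*{Bridges}

The \emph{flux} of a Borel set $B$ is
\[ \Phi_g(B)=\Pr_g\big(1_B(X_0)\ne1_B(X_1)\big). \]
We want to exclude large sets with very small flux. The boundary of such a set would meet about $r^{1-d}$ kicks of scale $r$. Resampling any one of them would turn it into a bridge, that is, the only place where the set leaks. But by Lemma \ref{twins} a chain has few bridges. We count them with the following inequality.

\begin{lemma}\label{leverage}
Let $T$ be a Hilbert--Schmidt contraction of the real space $L^2(m)$, and put $N(\psi)=2\langle\psi,\psi-T\psi\rangle$. There is a function $w\ge0$ with $\int w\,dm\le20\|T\|^2_{\HS}$ such that, for every $\psi$,
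\[ |T\psi-T^*\psi|^2\le w\,N(\psi)\quad\text{almost everywhere.} \]
\end{lemma}

\begin{proof}
Put $S=T-T^*$. Both $\|\psi-T\psi\|^2$ and $\|\psi-T^*\psi\|^2$ are at most $N(\psi)$, so $\|S\psi\|^2\le4N(\psi)$.

Let $(e_i)$ be an orthonormal eigenbasis of $(T+T^*)/2$, with eigenvalues $\lambda_i\le1$. Then $N(\psi)=\sum2(1-\lambda_i)\langle\psi,e_i\rangle^2$, and $Se_i=0$ if $\lambda_i=1$. By the Cauchy--Schwarz inequality we may take
\[ w=\sum_{\lambda_i<1}\frac{|Se_i|^2}{2(1-\lambda_i)}. \]
There are at most $4\|T\|_{\HS}^2$ terms with $\lambda_i>1/2$, and each has integral at most $4$. The other terms have total integral at most $\|S\|^2_{\HS}\le4\|T\|^2_{\HS}$.
\end{proof}

Choose $j$ such that $r=r_j$ is within a factor $2$ of $\exp(-\log^3J)$, and put $\gamma=r^{2d}$. Call $g$ \emph{leaky} if $\Phi_g(B)\ge\gamma$ whenever $\eps<m(B)<1-\eps$.

\begin{lemma}\label{bridges}
The probability that $g$ is leaky tends to $1$ as $J\to\infty$.
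\end{lemma}

\begin{proof}
For $p\in\cP_j$, put $V_p=B(p,11r)$ and
\[ \Phi^p_g(B)=\Pr_g\big(X_0\notin V_p,\ 1_B(X_0)\ne1_B(X_1)\big),\qquad
\beta_p(g)=\sup\{\Phi_g(B):\Phi^p_g(B)<\gamma\}. \]
Here and in the definition of leaky, it suffices to consider a countable dense family of sets $B$, so everything is measurable. We estimate $\E\sum_p\beta_p$ from both sides.

\smallskip\emph{Upper bound.}
Fix $g$ and $p$, and take $B$ with $\Phi^p_g(B)<\gamma$. Put $\psi=1_B$, $\Phi=\Phi_g(B)$ and $T=P^n$. Let
\[ \rho_p=\Pr_g\big(X_0\in V_p\text{ and }X_k\in V_p\text{ for some }0<|k|\le n\big). \]
Outside an event of probability at most $\rho_p+2n\gamma$, the condition $X_0\in V_p$ implies that $\psi(X_{-n})=\psi(X_0)$ and $\psi(X_1)=\psi(X_n)$. Conditioning on $X_0$, we get
\[ \int_{V_p}\big|(T\psi-T^*\psi)-(P\psi-\psi)\big|\,dm\le2\rho_p+4n\gamma. \]
As $\psi$ is an indicator function,
\[ \int_{V_p}|P\psi-\psi|\,dm=\Phi-\Phi_g^p(B),\qquad N(\psi)=\E_g|\psi(X_n)-\psi(X_0)|^2\le n\Phi. \]
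So Lemma \ref{leverage} and the Cauchy--Schwarz inequality give
\[ \Phi\le\Big(n\Phi\,m(V_p)\int_{V_p}w\,dm\Big)^{1/2}+2\rho_p+5n\gamma. \]
It follows that
\[ \beta_p(g)\le n\,m(V_p)\int_{V_p}w\,dm+4\rho_p+10n\gamma. \]
There are at most $Cr^{-d}$ balls $V_p$, and they have bounded overlap. In particular $\sum_p\rho_p\le C\,\Pr_g(\sep(X_{-n},\dots,X_n)<22r)$. By Lemmas \ref{loops} and \ref{twins},
\begin{equation}\label{upper}
\E\sum_p\beta_p\le L(n)\,r^d.
\end{equation}

\smallskip\emph{Lower bound.}
Suppose $g$ is not leaky, and take $B$ with $\eps<m(B)<1-\eps$ and $\Phi_g(B)<\gamma$. Resample the kick at $(p,r)$. This changes $H_j$ into $H'$, and $g$ into $g^p=g\circ e$, where $e=H_j^{-1}H'$ preserves $m$ and is the identity outside $V_p$. Therefore
\[ \Phi^p_{g^p}(B)<\gamma,\qquad \Phi_{g^p}(B)\ge m\{1_B\circ e\ne1_B\}-\gamma. \]
With $B'=H_j(B)$, this means that
\[ \beta_p(g^p)\ge\int|1_{B'}(H'x)-1_{B'}(H_jx)|\,dx-\gamma. \]
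Let $\E'$ denote the average over the resampling. Introduce a second resampling $H''$, use the triangle inequality and (K3), and sum over $p$. We obtain
\[ \sum_p\E'\beta_p(g^p)\ge cI-Cr^d,\qquad I=\rho^{-d}\iint_{d(y,z)<\rho}|1_{B'}(y)-1_{B'}(z)|\,dy\,dz, \]
where $\rho=ctr$.

We have the isoperimetric inequality $I\ge c\rho\,m(B')(1-m(B'))$. Indeed, averaging $1_{B'}$ against a smooth bump function of radius $\rho$ gives a function $u$ with $\|u-1_{B'}\|_{L^1}\le CI$ and $\|\nabla u\|_{L^1}\le CI/\rho$. The $L^1$ Poincar\'e inequality on the connected manifold $M$ then applies to $u$. Thus $I\ge ctr\eps$.

Finally, $g^p$ has the same law as $g$, so
\[ \E\sum_p\beta_p\ge\Pr(g\text{ is not leaky})\,(ctr\eps-Cr^d). \]
Compare this with \eqref{upper}. Since $d\ge2$ and $L(n)\le\exp(C\log^2J)$, both $L(n)r^{d-1}/t$ and $r^{d-1}/t$ tend to zero. The lemma follows.
\end{proof}

\subsection*{Freezing}

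Let $g$ be leaky, and put $\psi_N=\frac1N\sum_{k<N}P^k\varphi$. Then $|\psi_N|\le1$ and $|\psi_N-P\psi_N|\le2/N$, so
\[ \E_g|\psi_N(X_1)-\psi_N(X_0)|^2=2\langle\psi_N,\psi_N-P\psi_N\rangle\le4/N. \]
Consequently
\[ \int_{-1}^1\Phi_g(\{\psi_N>s\})\,ds=\E_g|\psi_N(X_1)-\psi_N(X_0)|\le2N^{-1/2}. \]
Let $N\ge N_0=\lceil4(\eps\gamma)^{-2}\rceil$. Then the levels $s$ with $\eps<m\{\psi_N>s\}<1-\eps$ form a set of length at most $\eps$. So $\psi_N$ is within $3\eps$ of its median in $L^1$. As it has mean zero, $\|\psi_N\|_{L^1}\le6\eps$. With $\tau=\lceil N_0/\eps\rceil$, we get
\begin{equation}\label{chain}
\E_g\Big(\frac1\tau\sum_{k<\tau}\varphi(X_k)\Big)^2\le\frac2{\tau^2}\sum_{N=1}^\tau N\langle\varphi,\psi_N\rangle\le14\eps.
\end{equation}

It remains to compare $(X_k)$ with the orbit $Y_k=G^k(X_0)$, in which the same layer $\eta$ is used at every step. The point $Y_{k+1}=\eta(gY_k)$ depends only on the kicks of $\eta$ centred within $11\ell$ of $gY_k$. Reveal these kicks as they are needed. As long as $gY_0,\dots,gY_k$ are $22\ell$-separated, none of the kicks needed at step $k$ has been revealed before, so they have their original law.

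Hence the two processes can be coupled so that they agree up to time $\tau$ unless $\sep(X_0,\dots,X_\tau)<22\Lambda\ell$. For fixed $\eps$ and large $J$ we have $\tau\le\exp(C\log^3J)$. By Lemma \ref{loops}, the coupling fails with probability at most
\[ \exp(C\log^6J)\,2^{-dJ}\longrightarrow0. \]
Together with \eqref{chain} and Lemma \ref{bridges}, this shows that the expectation of the left-hand side of \eqref{goal} is at most $14\eps+o(1)$. So for large $J$ some realization of $G$ satisfies \eqref{goal}. The Stirring Lemma is proved, and with it Theorem \ref{thA}. \qed

\section{Proof of Theorem \ref{thB}}

We treat homeomorphisms and continuous maps separately. In both cases we verify the hypotheses of Lemma \ref{crit}, with $\cD=\cC$.

Call a finite measure on a compact connected manifold \emph{good} if it has no atoms, is positive on nonempty open sets, and vanishes on the boundary. We use two theorems of Oxtoby and Ulam \cite{OU}; see also \cite{AP}.
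\begin{enumerate}[(OU1)]
\item Two good measures of equal mass are carried to one another by a homeomorphism that fixes the boundary pointwise.
\item If $d\ge2$, ergodic homeomorphisms are $C^0$-dense among those preserving a given volume on $M$.
\end{enumerate}

By \emph{cells} we mean finitely many compact connected $d$-dimensional submanifolds $R_i$ with boundary, which cover $M$ and have disjoint interiors and Lebesgue null boundaries. The simplices of a smooth triangulation are an example. For a homeomorphism $f$, draw an \emph{arrow} $i\to j$ if $f(\Int R_i)$ meets $\Int R_j$.

\begin{transport}
Let $w_{ij}>0$ when $i\to j$, and $w_{ij}=0$ otherwise. Let $\lambda^+$ and $\lambda^-$ be measures that are good on each cell, with
\[ \lambda^+(R_i)=\sum_jw_{ij},\qquad\lambda^-(R_i)=\sum_jw_{ji}. \]
Then there are homeomorphisms $h$ and $k$, preserving each cell, such that $(hfk)_*\lambda^+=\lambda^-$.
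\end{transport}

\begin{proof}
Let $m_{ij}$ be normalized Lebesgue measure on $\Int R_i\cap f^{-1}(\Int R_j)$, and put $\mu=\sum w_{ij}m_{ij}$. These open sets have dense union, so $\mu$ and $f_*\mu$ are good on each cell. On each cell they have the same masses as $\lambda^+$ and $\lambda^-$ respectively. Applying (OU1) in each cell gives $k$ and $h$ with $k_*\lambda^+=\mu$ and $h_*f_*\mu=\lambda^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB} for homeomorphisms]
Let $f$ be chain recurrent, let $\nu\in\cM_f$, and take a fine triangulation. Write $i\Rightarrow j$ if $f(R_i)\cap R_j\neq\emptyset$. A chain with sufficiently small jumps follows these relations, so the graph of $\Rightarrow$ is strongly connected.

Choose a Borel partition into sets $R_i'\subset R_i$, and put $\nu_{ij}=\nu(R_i'\cap f^{-1}R_j')$. These numbers vanish unless $i\Rightarrow j$. They form a \emph{circulation}, meaning that $\sum_j\nu_{ij}=\sum_j\nu_{ji}$ for every $i$.

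For each relation $i\Rightarrow j$, pick a point of $f(R_i)\cap R_j$. Take tiny disjoint balls around the points so obtained. In the corresponding ball choose $a_{ij}\in f(\Int R_i)$ and $b_{ij}\in\Int R_j$, with all these points distinct. Since $d\ge2$, some homeomorphism supported in the balls sends each $a_{ij}$ to $b_{ij}$. Composing it with $f$ gives $f_1$, for which every relation $i\Rightarrow j$ is an arrow.

The graph of arrows of $f_1$ is thus strongly connected. Adding up cycles, we find a circulation $(w^0_{ij})$ of total mass one that is positive exactly on the arrows. Put $w_{ij}=(1-\theta)\nu_{ij}+\theta w^0_{ij}$, with $\theta>0$ small. Choose a volume $\lambda$ with $\lambda(R_i)=\sum_jw_{ij}$ for all $i$.

The Transport Lemma gives $g=hf_1k$ preserving $\lambda$. If the triangulation is fine and $\theta$ is small, then $g$ is close to $f$ and $\lambda$ is close to $\nu$. A homeomorphism that preserves a volume is chain recurrent, so this proves the last assertion of the theorem. By (OU2) we may perturb $g$ to be ergodic for $\lambda$, which gives hypothesis (b).

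For (a), it suffices to approximate $g$ by $\lambda$-preserving homeomorphisms with two persistent periodic orbits. This is a known construction (compare \cite{DF}), which we recall. Take a recurrent point $p$ and a small ball around it. Close the orbit at its first return to the ball, by a $\lambda$-preserving homeomorphism supported there. Let $q$ be the period.

In a volume-preserving chart at $p$, take a hyperbolic linear map $A$ of determinant $\pm1$ such that the germ $A\circ g^{-q}$ preserves orientation. By the stable homeomorphism theorem (\cite{Ki,Qu}; it is classical for $d\le3$), this is the germ of a homeomorphism supported in an arbitrarily small ball $U$. That homeomorphism preserves $\lambda$ near $p$. By (OU1), applied to $U$ minus a smaller ball, we can correct it away from $p$ so that it preserves $\lambda$ everywhere.

After composing with it, the return map at $p$ is $A$. This fixed point has index $\pm1$, so every $C^0$-close map has a periodic orbit near that of $p$. Repeating the construction away from this orbit gives a second one.
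\end{proof}

\begin{proof}[Proof of Theorem \ref{thB} for continuous maps]
We begin with a stretching operation. Let $u:M\to M$ be continuous and let $\eps>0$ be small. Let $\rho>0$ be so small that $u$ varies by less than $\eps$ on each ball of radius $\rho$.

Take a finite $\rho/2$-dense set, and tiny disjoint discs around its points. On the disc around $p$, redefine $u$ so that it maps a smaller disc homeomorphically onto $\overline{B(u(p),4\eps)}$, interpolating inside the convex ball $B(u(p),5\eps)$. The new map $u'$ is $10\eps$-close to $u$. By a degree argument, every continuous $g$ with $d_{C^0}(g,u')<\eps$ satisfies
\begin{equation}\label{cover}
g(B(x,\rho))\supset B(u(x),2\eps)\quad\text{for all }x.
\end{equation}

Let $f$ be chain recurrent. Put $g_0=f$ and $\eps_k=100^{-k}\eps$. Obtain $g_{k+1}$ by stretching $g_k$ with parameters $\eps_k$ and $\rho_k\le\eps_{k+1}$. The $g_k$ converge to a map $g$ that is $11\eps$-close to $f$, and $d_{C^0}(g,g_{k+1})<\eps_k$ for all $k$. By \eqref{cover}:
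\begin{enumerate}[(1)]
\item for $k\ge1$, the image under $g$ of any ball of radius $\rho_k$ contains a ball of radius $\rho_{k-1}$;
\item $g(B(x,\rho_0))\supset\overline{B(y,\rho_0)}$ whenever $d(f(x),y)<\eps$.
\end{enumerate}
By (1), every nonempty open set has an iterate containing a ball of radius $\rho_0$. By (2), orbits starting in that ball $\rho_0$-shadow every $\eps$-chain of $f$ that starts at its centre. Since $\eps$-chains join any two points, $g$ is topologically transitive. Hence it is chain recurrent.

For (a), choose in advance two disjoint periodic $\eps$-chains of $f$. One can be obtained by moving the points of the other slightly. Take $\rho_0$ less than half their distance. Property (2) holds for every map near $g$. Such a map therefore has two forward orbits with disjoint closures, and is not uniquely ergodic.

For (b), fix $\nu\in\cM_f$ and $\delta>0$, and take $\eps$ small compared with $\delta$. Approximate $\nu$ by a convex combination of ergodic measures. Join long pieces of their generic orbits by $\eps$-chains of bounded length. In this way we find, for every large $n$ and from every starting point, an $\eps$-chain of length $n$ whose empirical measure is close to $\nu$.

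Take a fine triangulation. By shadowing, for large $n$ the open set
\[ O=\{x:\dist(e^g_n(x),\nu)<\delta/2\} \]
meets the interior of every simplex. Let $h$ be a homeomorphism that preserves each simplex and squeezes most of it into $O$, so that $m(h^{-1}O)>1-\delta$. Then $h^{-1}gh$ is chain recurrent, and its empirical measures are $h^{-1}_*e_n^g(hx)$. If the triangulation is fine enough, it is close to $g$ and it $\delta$-imitates $\nu$.
\end{proof}

\section{Proof of Theorem \ref{thC}}

We use the Transport Lemma again, this time with weights that drain towards finitely many discs.

Let $f$ be a homeomorphism and take a fine triangulation. In each terminal strongly connected component of the graph of arrows, choose a simple cycle $i_1\to\dots\to i_q\to i_1$. Every vertex leads to one of these cycles.

For each cycle, choose small closed discs $D_s\subset\Int R_{i_s}$ with $f(D_s)\subset\Int R_{i_{s+1}}$, where indices are taken modulo $q$. Compose $f$ with homeomorphisms supported in the interiors of these simplices, so that the resulting map $f_1$ satisfies
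\[ f_1(D_s)\subset\Int D_{s+1}. \]
The graph of arrows is unchanged. Let $D$ be the union of all the discs.

Now take as cells the discs, together with the simplices from which the interiors of the discs have been removed. The latter are connected, since $d\ge2$. Each disc has a single outgoing arrow, to the next disc.

Every other cell leads to a disc. Indeed, if it comes from a simplex of a cycle, then points just outside $D_s$ are mapped into $\Int D_{s+1}$. Otherwise, each of its old arrows still leads either to the same simplex or to the disc in that simplex.

From each cell that is not a disc, start a random walk that follows a uniformly chosen outgoing arrow, and stop it when it reaches a disc. Let $w_{ij}$ be the total expected number of crossings of the arrow $i\to j$. Give weight $1$ to the arrows between discs. All these weights are finite and positive, and for each cell $R_i$ that is not a disc,
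\[ \sum_jw_{ij}=1+\sum_jw_{ji}. \]
Let $\lambda^+$ and $\lambda^-$ be the multiples of $m$ on each cell that have the masses required by the Transport Lemma. Then $\lambda^-\le\theta\lambda^+$ on $M\setminus D$, for some $\theta<1$.

The lemma gives $g=hf_1k$ with $g_*\lambda^+=\lambda^-$. This map is close to $f$ and still satisfies $g(D_s)\subset\Int D_{s+1}$. Let $Y_n$ be the set of points whose iterates $x,\dots,g^n(x)$ all avoid $D$. Since $Y_{n+1}\subset g^{-1}(Y_n)$,
\[ \lambda^+(Y_{n+1})\le\lambda^-(Y_n)\le\theta\lambda^+(Y_n). \]
As $\lambda^+$ is equivalent to $m$, Lebesgue almost every orbit enters $D$. This remains true if we compose $g$ on the left with homeomorphisms supported in $D$.

For each cycle, identify $D_1$ with the unit ball. The return map $S=g^q$ sends it into its interior. After one such composition we may assume that $S(0)=0$. Choose a continuous strictly increasing function $\omega$ on $[0,1]$, with $\omega(0)=0$ and $\omega(1)<1$, such that $|S(x)|\le\omega(|x|)$. Compose once more, with a radial homeomorphism of $D_1$ that fixes the boundary and sends radius $\omega(s)$ to radius $s/2$.

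The return map now satisfies $|S(x)|\le|x|/2$. So each cycle of discs lies in the basin of a single attracting periodic orbit, and these finitely many basins have full Lebesgue measure. \qed

\begin{thebibliography}{AKN}\small
\bibitem[AA]{AA} F. Abdenur, M. Andersson, Ergodic theory of generic continuous maps, \emph{Comm. Math. Phys.} 318 (2013).
\bibitem[AKN]{AKN} M. Aizenman, H. Kesten, C. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, \emph{Comm. Math. Phys.} 111 (1987).
\bibitem[AHK]{AHK} E. Akin, M. Hurley, J. Kennedy, Dynamics of topologically generic homeomorphisms, \emph{Mem. Amer. Math. Soc.} 164 (2003).
\bibitem[AP]{AP} S. Alpern, V. Prasad, \emph{Typical dynamics of volume preserving homeomorphisms}, Cambridge University Press, 2000.
\bibitem[Ar]{Ar} M.-C. Arnaud, Le ``closing lemma'' en topologie $C^1$, \emph{M\'em. Soc. Math. Fr.} 74 (1998).
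\bibitem[Av]{Av} A. Avila, On the regularization of conservative maps, \emph{Acta Math.} 205 (2010).
\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016).
\bibitem[BC]{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004).
\bibitem[BDP]{BDP} C. Bonatti, L. D\'iaz, E. Pujals, A $C^1$-generic dichotomy for diffeomorphisms, \emph{Ann. of Math.} 158 (2003).
\bibitem[BGV]{BGV} C. Bonatti, N. Gourmelon, T. Vivier, Perturbations of the derivative along periodic orbits, \emph{Ergodic Theory Dynam. Systems} 26 (2006).
\bibitem[BK]{BK} R. Burton, M. Keane, Density and uniqueness in percolation, \emph{Comm. Math. Phys.} 121 (1989).
\bibitem[CCE]{CCE} E. Catsigeras, M. Cerminara, H. Enrich, The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting, \emph{Ergodic Theory Dynam. Systems} 35 (2015).
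\bibitem[CE]{CE} E. Catsigeras, H. Enrich, SRB-like measures for $C^0$ dynamics, \emph{Bull. Pol. Acad. Sci. Math.} 59 (2011).
\bibitem[DF]{DF} F. Daalderop, R. Fokkink, Chaotic homeomorphisms are generic, \emph{Topology Appl.} 102 (2000).
\bibitem[DKK]{DKK} D. Dolgopyat, V. Kaloshin, L. Koralov, Sample path properties of the stochastic flows, \emph{Ann. Probab.} 32 (2004).
\bibitem[HK]{HK} F. Hofbauer, G. Keller, Quadratic maps without asymptotic measure, \emph{Comm. Math. Phys.} 127 (1990).
\bibitem[KH]{KH} V. Kaloshin, B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007).
\bibitem[Ki]{Ki} R. Kirby, Stable homeomorphisms and the annulus conjecture, \emph{Ann. of Math.} 89 (1969).
\bibitem[KS]{KS} S. Kiriki, T. Soma, Takens' last problem and existence of non-trivial wandering domains, \emph{Adv. Math.} 306 (2017).
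\bibitem[Ma]{Ma} R. Ma\~n\'e, An ergodic closing lemma, \emph{Ann. of Math.} 116 (1982).
\bibitem[OU]{OU} J. Oxtoby, S. Ulam, Measure-preserving homeomorphisms and metrical transitivity, \emph{Ann. of Math.} 42 (1941).
\bibitem[Pa]{Pa} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000).
\bibitem[Qu]{Qu} F. Quinn, Ends of maps III: dimensions 4 and 5, \emph{J. Differential Geom.} 17 (1982).
\bibitem[Ro]{Ro} C. Robinson, Generic properties of conservative systems I, II, \emph{Amer. J. Math.} 92 (1970).
\bibitem[Ru]{Ru} D. Ruelle, Historical behaviour in smooth dynamical systems, in \emph{Global analysis of dynamical systems}, Institute of Physics, 2001.
\bibitem[Ta]{Ta} A. Talebi, Non-statistical rational maps, \emph{Math. Z.} 302 (2022).
\bibitem[Tk]{Tk} F. Takens, Orbits with historic behaviour, or non-existence of averages, \emph{Nonlinearity} 21 (2008).
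\end{thebibliography}

\end{document}
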